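# Bott's vanishing theorem is sharp in odd codimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that $H^j(BSO(n);\mathbb Q)\to H^j(B\Gamma_n^+;\mathbb Q)$ is injective for all $j<2n$. For odd $n$, Bott's vanishing theorem therefore gives all universal relations among the rational Pontryagin classes of smooth foliations of codimension $n$. We also construct non-trivial rigid secondary classes of unframed foliations.

## 1. Introduction

Let $B\Gamma_n$ be Haefliger's classifying space for $C^\infty$ foliations of codimension $n$, and $B\Gamma_n^+$ its transversely oriented version. The normal bundle induces
$$\nu^*:H^j(BSO(n);\mathbb Q)\longrightarrow H^j(B\Gamma_n^+;\mathbb Q).$$
Bott [B1] proved that $\nu^*$ kills all Pontryagin polynomials of degree greater than $2n$. Whether $\nu^*$ is injective up to that degree has remained open. Injectivity would follow from the Haefliger–Thurston conjecture that the homotopy fibre of $\nu$ is $2n$-connected; see the problem list [NY, §9].

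The best previous results that I know are these.

* Thurston [T1] proved that the fibre is $(n+1)$-connected. Hence $\nu^*$ is injective for $j\le n+2$.
* Lawson [L] observed, using products, that $\nu^*p_1^k\ne0$ for $2k\le n$.
* Hurder [H2, §2] proved that the monomials $\prod p_i^{k_i}$ with $\sum(4i-2)k_i\le n$ have independent images.

The 2021 preprint [Mg] announced $(2n-1)$-connectivity. To my knowledge that claim was withdrawn. The later sources [H1, H2, NY] treat the problem as open, and we do not use it.

**Theorem A.** *The map $\nu^*$ is injective for every $n$ and every $j<2n$. For odd $n$, its kernel is exactly the ideal of classes of degree greater than $2n$.*

The second assertion follows from the first and Bott's theorem, since $H^{2n}(BSO(n);\mathbb Q)=0$ for odd $n$. For example, the degree $4k$ component of the Pontryagin character is non-zero for $n\ge2k+1$. It vanishes for $n\le 2k-1$ by Bott's theorem, and the results above detect it only for $n\ge4k-2$.

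Our second result concerns the characteristic map $\Delta:H^*(WO_n)\to H^*(B\Gamma_n;\mathbb R)$, where
$$WO_n=\Lambda(h_i: i\le n\text{ odd})\otimes\mathbb R[c_1,\dots,c_n]/(\deg>2n),\qquad \deg c_i=2i,\quad dh_i=c_i .$$
A class is *rigid* if it comes from $H^*(WO_{n+1})$. Non-trivial rigid secondary classes are known for framed foliations. Without a framing, Hurder [H2, §1] records that Pontryagin classes are the only known non-zero elements in the image of $H^*(B\Gamma_{n+1};\mathbb R)\to H^*(B\Gamma_n;\mathbb R)$. Write $h_I=\prod_{i\in I}h_i$.

**Theorem B.** *The following rigid secondary classes have linearly independent images under $\Delta$:*

* *for odd $n\ge5$, the classes $h_Ic_2^{(n-1)/2}$ with $\emptyset\ne I\subset\{3,5,\dots,n-2\}$;*
* *for even $n\ge8$, the classes $h_Ic_2^{(n-2)/2}$ with $\emptyset\ne I\subset\{5,7,\dots,n-3\}$.*

We do not settle injectivity in the single remaining degree $2n$ for even $n\ge4$, nor the Haefliger–Thurston conjecture itself.

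**Method.** The key step of Álvarez López and Nozawa [AN, §4.2] is to complexify a foliated bundle fibrewise so that a class of the fibre dies, and to spread this vanishing over an arbitrary base by a spectral sequence. They also change characteristic classes by fibrewise maps of higher degree [AN, §8.3]. We adapt the second idea, and one of our steps resembles the first. A degree two map on one hemisphere of a sphere bundle creates a Pontryagin class, but wastes one transverse dimension. We then enlarge the rotations of the sphere to complex affine maps. This kills a homology class, and the null-homology recovers the wasted dimension. The construction can therefore be iterated with a total loss of only one dimension.

## 2. Structures and sphere bundles

Coefficients are rational unless stated otherwise. We replace spaces by CW approximations when needed.

### Foliated line bundles

Let $A$ be $\mathbb R$ or $\mathbb T=\mathbb R/\mathbb Z$. Let $\Gamma_n^A$ be the étale groupoid of germs, at points of $\mathbb R^n$, of maps
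$$(v,t)\longmapsto(\gamma(v),\,t+F(v)),\qquad t\in A.$$
Here $\gamma$ is an orientation-preserving local diffeomorphism and $F$ is smooth. An *$(n,A)$-structure* on $X$ is a cocycle with values in $\Gamma_n^A$. Its charts may equally take values in any oriented $n$-manifold. It is pulled back from a universal structure by a map $X\to B\Gamma_n^A$, unique up to homotopy [Ha].

Every such structure has an underlying Haefliger structure, with normal bundle $\nu$. An $(n,\mathbb T)$-structure also has a Hermitian line bundle $L$, with transition germs $(v,\zeta)\mapsto(\gamma(v),g(v)\zeta)$, where $g=e^{2\pi iF}$. Put $u=c_1(L)$. On a product, we add codimensions and tensor the line bundles.

The *standard torus* is $T^2$ with transverse coordinate $v$ and the line bundle defined by
$$(v,s,\zeta)\sim(v+1,s,\zeta)\sim(v,s+1,e^{2\pi iv}\zeta).$$
This is a $(1,\mathbb T)$-structure with trivial normal bundle. Orient it so that $\langle u,[T^2]\rangle=1$.

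A *basic function* for a Haefliger structure is given locally by germs of smooth functions of the transverse coordinates, compatibly with the transitions. A basic function $f$ on $X$ defines an $(n,\mathbb R)$-structure $X_f$ on $X\times S^1$, with holonomy $t\mapsto t+f$ around the circle. For $z\in H_d(X)$, let
$$[z;f]\in H_{d+1}(B\Gamma_n^{\mathbb R})$$
be the image of $z\times[S^1]$. This class is natural in $X$ and linear in $z$. It is additive in $f$: put holonomies $f,f'$ on $X\times T^2$ and restrict to the diagonal circle. In particular $[z;0]=0$.

**Lemma 1.** *Suppose $[z;1]=0$. Then there are a space $X'$ with an $(n,\mathbb T)$-structure and a class $z'\in H_{d+2}(X')$ such that $u^2=0$ and*
$$\langle u\,\phi(\nu),z'\rangle=\langle\phi(\nu),z\rangle\qquad\text{for all }\phi\in H^d(BSO(n)).$$

*Proof.* Factor the classifying map of $X_1$ as a collared inclusion $X\times S^1\subset W$ followed by a weak equivalence $W\to B\Gamma_n^{\mathbb R}$. Then $z\times[S^1]$ vanishes in $H_*(W)$.

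Reduce the structure on $W$ modulo $\mathbb Z$. The holonomy around $S^1$ becomes trivial, so the structure extends to $X'=W\cup(X\times D^2)$.

A continuous section of the $\mathbb R$-bundle trivializes $L$ over $W$. On $X\times S^1$ this trivialization differs, up to homotopy, from the one on $X\times D^2$ by the projection to $S^1$ or its inverse. Thus $u$ is the pull-back of an integral generator of $H^2(D^2/S^1)$ under the collapse map $X'\to D^2/S^1$. In particular $u^2=0$.

The class $z\times[D^2]\in H_{d+2}(X',W)$ has zero boundary. A lift to $H_{d+2}(X')$, with the appropriate sign, is the required $z'$. ∎

### Branched sphere bundles

Let $X$ carry a $(q,\mathbb T)$-structure. Let $\pi:P\to X$ be the $\mathbb{CP}^1$-bundle obtained by adding a section at infinity to $L$.

For integers $a,b\ge1$, define a Haefliger structure $\mathcal H_{a,b}$ of codimension $q+2$ on $P$ by the charts
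$$(v,\zeta^a)\quad\text{where }\zeta\ne\infty,\qquad (v,\zeta^{-b})\quad\text{where }\zeta\ne0 .$$
Charts of the same kind are related by $(v,w)\mapsto(\gamma(v),g(v)^aw)$ or $(\gamma(v),g(v)^{-b}w)$. The two kinds are related, where $\zeta\ne0,\infty$, by the branch of $w\mapsto w^{-b/a}$ determined by $\zeta$. Charts of a Haefliger structure need not be submersions, so the branching is allowed.

The normal bundle is isomorphic to $\pi^*\nu\oplus N$, where $N$ is the complex line bundle of the $w$-direction. Put $x=c_1(N)$. The section $\zeta\partial_\zeta$ of $N$ vanishes to orders $a$ and $b$ along $0$ and $\infty$. Hence $x=a\theta_0+b\theta_\infty$, where $\theta_0,\theta_\infty$ are the Thom classes of these two sections. They satisfy
$$\theta_0\theta_\infty=0,\qquad \theta_0^2=u\theta_0,\qquad \theta_\infty^2=-u\theta_\infty.$$
For $\mathcal H_{1,2}$, integration over the fibre therefore gives
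$$\pi_!(1)=0,\qquad \pi_!(x^j)=\bigl(1-(-2)^j\bigr)u^{j-1}\quad(j\ge1).\tag{1}$$
The coefficient is never zero.

Write $\pi^!:H_d(X)\to H_{d+2}(P)$ for the transfer dual to $\pi_!$. It is natural under pull-back of oriented sphere bundles. The next proposition is the main step, and is proved in §3.

**Proposition 2.** *For the structure $\mathcal H_{1,2}$, we have $[\pi^!y;1]=0$ for every $y\in H_*(X)$.*

## 3. The complex affine enlargement

### Vanishing in the fibre

Let $\tau_c$ denote translation by $c$. We need Meisters' identity [Ms]: there are compactly supported real distributions $S,T$ on $\mathbb R$ with
$$\delta'=(1-\tau_1)S+(1-\tau_{\sqrt2})T.\tag{2}$$

We recall a proof. For some $c>0$ we have $|1-e^{2\pi ik\sqrt2}|\ge c/|k|$ for all integers $k\ne0$. Fourier series thus give a $1$-periodic distribution $T_0$ with $(1-\tau_{\sqrt2})T_0=\sum_k\tau_k\delta'$. Choose $\chi\in C_c^\infty(\mathbb R)$ with $\sum_k\tau_k\chi=1$. Put $T=\chi T_0$ and $R=\delta'-(1-\tau_{\sqrt2})T$. Then $\sum_k\tau_kR=0$. So $S=\sum_{k\ge0}\tau_kR=-\sum_{k<0}\tau_kR$ has compact support, and $(1-\tau_1)S=R$.

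Let $M\subset\mathbb R^q$ be open. Let $\mathcal M_r$ be the space of smooth real functions on $M\times\mathbb R^r$ whose support is proper over $M$. We identify $\mathcal M_2$ with the smooth functions on $M\times\mathbb{CP}^1$ that vanish near $M\times\{\infty\}$. Put $\mathcal V=C^\infty(M,\mathbb C)$.

Let $G(M)$ be the **discrete** group of transformations of $M\times\mathbb{CP}^1\times\mathbb R$ of the form
$$(v,\zeta,t)\longmapsto\bigl(v,\ 2^k\zeta+\beta(v),\ t+F(v,\zeta)\bigr),\qquad k\in\mathbb Z,\ \beta\in\mathcal V,\ F\in\mathcal M_2.\tag{3}$$
Thus $G(M)=\mathcal M_2\rtimes\mathcal A$, where $\mathcal A=\mathcal V\rtimes\mathbb Z$. Let $\psi$ be the automorphism of $G(M)$ that replaces $F$ by $2F$.

**Lemma 3.** *The operator $\psi_*-2$ is invertible on $H_*(G(M))$.*

*Proof.* We first show that $H_*(\mathcal A;\mathcal M_2)=0$.

Write $\zeta=s_1+is_2$. For $r=0,1,2$, let $\mathcal V$ act on $\mathcal M_r$ by translation in the first $r$ of these coordinates. For $r=1,2$ there is an exact sequence of $\mathcal V$-modules
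$$0\to\mathcal M_r\xrightarrow{\ \partial/\partial s_r\ }\mathcal M_r\xrightarrow{\ \int ds_r\ }\mathcal M_{r-1}\to0.$$
Convolutions with $S$ and $T$ in the variable $s_r$ are $\mathcal V$-module endomorphisms of $\mathcal M_r$. The translations $\tau_1,\tau_{\sqrt2}$ in that variable belong to the abelian group $\mathcal V$, so they induce the identity on $H_*(\mathcal V;\mathcal M_r)$. By (2), $\partial/\partial s_r$ induces zero there.

The two long exact sequences now show that integration over $\mathbb C$ gives an injection
$$H_j(\mathcal V;\mathcal M_2)\hookrightarrow H_j(\mathcal V;\mathcal M_0)=\Lambda^j_{\mathbb Q}\mathcal V\otimes_{\mathbb Q}\mathcal M_0 .$$
Conjugation by $\zeta\mapsto2\zeta$ multiplies $\mathcal V$ by $2$ and integrals by $4$. It therefore acts on $H_j(\mathcal V;\mathcal M_2)$ by the scalar $2^{j+2}\ne1$. Hence $H_*(\mathbb Z;H_j(\mathcal V;\mathcal M_2))=0$ for all $j$, and so $H_*(\mathcal A;\mathcal M_2)=0$.

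Now consider the Hochschild–Serre spectral sequence
$$E^2_{i,j}=H_i(\mathcal A;\Lambda^j_{\mathbb Q}\mathcal M_2)\Longrightarrow H_{i+j}(G(M)).$$
The automorphism $\psi$ acts on row $j$ by $2^j$, and row $1$ is zero. Thus $\psi_*-2$ is invertible on $E^2$, and hence on the abutment. ∎

### Vanishing over any base

**Lemma 4.** *Let $f\in C_c^\infty(\mathbb C)$ be real and rotation invariant, regarded as a basic function for $\mathcal H_{1,1}$. Then $[\pi^!y;f]=0$ for every $y\in H_*(X)$.*

*Proof.* By naturality we may assume that $X$ is a finite simplicial complex.

*Step 1: a diagram of charts.* Subdivide $X$ so finely that each closed simplex $\sigma$ lies in a chart, giving a map $\varphi_\sigma:\sigma\to\mathbb R^q$. By compactness we can also arrange that the transition germs along each face $\rho\le\sigma$ come from one map
$$\varepsilon_{\sigma\rho}(v,\zeta)=(\gamma_{\sigma\rho}(v),\,g_{\sigma\rho}(v)\zeta),$$
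defined for $v$ near $\varphi_\rho(\rho)$. The cocycle identities hold near these compact sets.

By descending induction on dimension, choose open sets $M_\sigma\supset\varphi_\sigma(\sigma)$ such that $\gamma_{\sigma\rho}(M_\rho)\subset M_\sigma$ and $\varepsilon_{\sigma'\sigma}\varepsilon_{\sigma\rho}=\varepsilon_{\sigma'\rho}$ over $M_\rho$. Extend $\varepsilon_{\sigma\rho}$ to $M_\rho\times\mathbb{CP}^1\times\mathbb R$ by the identity on $\mathbb R$.

*Step 2: the enlargement.* For $\eta\in G(M_\sigma)$, let $\varepsilon_{\sigma\rho}^*\eta\in G(M_\rho)$ be determined by
$$\eta\circ\varepsilon_{\sigma\rho}=\varepsilon_{\sigma\rho}\circ\varepsilon_{\sigma\rho}^*\eta.$$
In (3), this keeps $k$, replaces $\beta$ by $g^{-1}(\beta\circ\gamma)$, and replaces $F$ by $F\circ\varepsilon$. So $\sigma\mapsto G(M_\sigma)$ is a contravariant functor on the face poset $\mathcal C$, and $\psi$ is a natural automorphism of it.

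Let $\widehat{\mathcal C}$ be its Grothendieck construction. The objects are the simplices. The morphisms $\rho\to\sigma$ are the symbols $\varepsilon_{\sigma\rho}\eta$ with $\eta\in G(M_\rho)$, composed by the displayed rule.

Such a morphism maps $\rho$ to $\sigma$ by inclusion. It maps $\rho\times\mathbb{CP}^1$ to $\sigma\times\mathbb{CP}^1$ by
$$(p,\zeta)\longmapsto\bigl(p,\ g_{\sigma\rho}(v)(2^k\zeta+\beta(v))\bigr),\qquad v=\varphi_\rho(p).$$
We obtain an oriented sphere bundle with complex affine structure group,
$$\widehat\pi:\widehat P=\operatorname*{hocolim}_{\widehat{\mathcal C}}(\sigma\times\mathbb{CP}^1)\longrightarrow\widehat X=\operatorname*{hocolim}_{\widehat{\mathcal C}}\sigma\simeq B\widehat{\mathcal C}.$$
Taking the germ of $\varepsilon_{\sigma\rho}\circ\eta$ at $(\varphi_\rho(p),\zeta)$ is continuous and compatible with composition. It therefore defines a $(q+2,\mathbb R)$-structure on $\widehat P$, with charts in the manifolds $M_\sigma\times\mathbb{CP}^1$.

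*Step 3: the class dies.* By Thomason's theorem [Th], $B\widehat{\mathcal C}\simeq\operatorname{hocolim}_{\mathcal C^{op}}BG(M_\sigma)$. This gives a natural spectral sequence
$$H_i\bigl(\mathcal C^{op};H_j(G(M_\sigma))\bigr)\Longrightarrow H_{i+j}(\widehat X).$$
By Lemma 3, $\psi_*-2$ is invertible on $H_*(\widehat X)$.

Since $f$ is rotation invariant, the elements $t\mapsto t+f(\zeta)$ of the groups $G(M_\sigma)$ are compatible with all $\varepsilon_{\sigma\rho}^*$. They define a functor $\mathcal C\times\mathbb Z\to\widehat{\mathcal C}$. Using $\operatorname{hocolim}_{\mathcal C}\sigma\simeq X$, we get a map $\iota:X\times S^1\to\widehat X$.

Composing this functor with $\psi$ is the same as precomposing it with doubling on $\mathbb Z$. Thus $\iota_*(y\times[S^1])$ is killed by $\psi_*-2$, so it is zero.

By construction, $\iota^*\widehat P$ is $P\times S^1$ with the structure $P_f$. By naturality of the transfer, $[\pi^!y;f]$ is the image of $\widehat\pi^!\iota_*(y\times[S^1])=0$. ∎

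### Proof of Proposition 2

Choose a smooth radial function $f$ equal to $1$ for $|\zeta|\le1$ and to $0$ for $|\zeta|\ge2$. It is basic for every $\mathcal H_{a,b}$. We indicate the structure in use by a subscript.

The structures $\mathcal H_{1,2}$ and $\mathcal H_{1,1}$ agree away from infinity. Glue two copies of $P$, one with each structure, along $\{|\zeta|\le3\}$. The two outer disc bundles form a third sphere bundle, on which $f=0$.

In the glued space, the difference of the first two transfers of $y$ is the transfer for this third bundle. This is an identity of fundamental cycles when $y$ is represented by a closed oriented manifold, and such classes span rational homology by Thom's theorem. Hence, by Lemma 4,
$$[\pi^!y;f]_{1,2}=[\pi^!y;f]_{1,1}=0.$$

In the same way, gluing along $\{|\zeta|\ge1/2\}$ gives
$$[\pi^!y;1-f]_{1,2}=[\pi^!y;1-f]_{2,2}.$$
Now $\mathcal H_{2,2}$ is the pull-back, under $\zeta\mapsto\zeta^{-2}$, of the structure $\mathcal H_{1,1}$ associated with $L^{-2}$. This fibrewise map sends the transfer of $y$ to twice the transfer of $y$. The function $1-f$ is the pull-back of a smooth compactly supported radial function. So the right side vanishes by Lemma 4.

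Adding the two equalities gives $[\pi^!y;1]_{1,2}=0$. ∎

## 4. Independence of the Pontryagin classes

For a partition $\mu$, let $s_\mu$ be the Pontryagin polynomial given by the monomial symmetric function of type $\mu$ in the Pontryagin roots. The $s_\mu$ with $|\mu|=k$ form a basis of the Pontryagin polynomials of degree $4k$. If $N$ is a complex line bundle with $c_1(N)=x$, then
$$s_\mu(E\oplus N)=s_\mu(E)+\sum_i s_{\mu\setminus i}(E)\,x^{2i}.\tag{4}$$
Here $i$ runs over the distinct parts of $\mu$, and $\mu\setminus i$ is $\mu$ with one copy of $i$ removed.

**Proposition 5.** *For every partition $\lambda$ of $k\ge0$, there are a space $Y$ with a $(2k+1,\mathbb T)$-structure and a class $y\in H_{4k+2}(Y)$ such that*
$$u^2=0,\qquad\langle u\,s_\mu(\nu),y\rangle=\delta_{\lambda\mu}\quad\text{whenever }|\mu|=k.$$

*Proof.* For the empty partition, take the standard torus.

Suppose $(Y,y)$ works for $\lambda$, with Chern class $u_Y$. We add a part $r\ge1$. Put
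$$X=Y\times(T^2)^{2r-2},\qquad y_X=y\times[T^2]^{2r-2}.$$
The codimension of $X$ is $2k+2r-1$. Its Chern class is $u=u_Y+u_1+\dots+u_{2r-2}$, a sum of classes of square zero.

Give the sphere bundle $P\to X$ the structure $\mathcal H_{1,2}$, of codimension $2(k+r)+1$. Let $z=\pi^!y_X\in H_{4(k+r)}(P)$. For $|\mu|=k+r$, equations (1) and (4) give
$$\langle s_\mu(\nu_P),z\rangle=\sum_i(1-4^i)\,\bigl\langle s_{\mu\setminus i}(\nu_Y)\,u^{2i-1},\,y_X\bigr\rangle .$$

A monomial in the expansion of $u^{2i-1}$ contributes only if it is square-free and contains all of $u_1,\dots,u_{2r-2}$. Its length is odd, so it must also contain $u_Y$. This forces $i=r$. Therefore
$$\langle s_\mu(\nu_P),z\rangle=(1-4^r)(2r-1)!\;\delta_{\mu,\lambda\cup r}.$$

By Proposition 2, $[z;1]=0$. Apply Lemma 1 and rescale the resulting class. This gives the required pair for $\lambda\cup r$, still in codimension $2(k+r)+1$. ∎

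Suppose now that $4k<2n$, so that $2k+1\le n$. Add trivial transverse directions to the structures of Proposition 5. The classes $u\cap y$ then give elements of $H_{4k}(B\Gamma_n^+)$ dual to the $\nu^*s_\mu$. Thus $\nu^*$ is injective on Pontryagin polynomials of degree less than $2n$. This proves Theorem A for odd $n$. For even $n$, it remains to treat the Euler class.

## 5. Euler classes and rigid classes

We use the theorem of Borel and Yang [BY]: for $m\ge2$, restriction from continuous cohomology is an isomorphism
$$H_c^*(SL_m(\mathbb R);\mathbb R)\cong H^*(SL_m(\mathbb Q);\mathbb R).$$
The left side is $H^*(\mathfrak{sl}_m(\mathbb R),SO(m))$. For odd $m$, it is the exterior algebra on the secondary classes $h_3,h_5,\dots,h_m$ of the standard flat bundle. For even $m$, the Euler class of that bundle is a non-zero element. See [KT] for these classes.

Let $\Pi$ be the discrete group of transformations
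$$(v,\zeta)\longmapsto(Cv+b,\ e^{2\pi i\ell(v)}\zeta)$$
of $\mathbb R^m\times\mathbb C$. Here $C\in SL_m(\mathbb Q)$, $b\in\mathbb Q^m$, and $\ell$ is an affine function with rational coefficients. The space $X_m=E\Pi\times_\Pi\mathbb R^m\simeq B\Pi$ carries an $(m,\mathbb T)$-structure. Its normal bundle is the standard flat bundle $E$.

**Lemma 6.** *The map $\alpha\mapsto\alpha u^m$ from $H^*(SL_m(\mathbb Q);\mathbb R)$ to $H^{*+2m}(X_m;\mathbb R)$ is injective.*

*Proof.* The kernel $K$ of $\Pi\to SL_m(\mathbb Q)$ is a central extension of $\mathbb Q^{2m}$ by the torsion group $\mathbb Q/\mathbb Z$. So $H^j(K;\mathbb R)$ vanishes for $j>2m$ and is one-dimensional for $j=2m$.

Taking $b$ and $\ell$ integral gives a subgroup $\mathbb Z^{2m}\subset K$. The structure restricted to it is that of a product of $m$ standard tori. Hence $u^m|_K\ne0$, and this invariant class spans $H^{2m}(K;\mathbb R)$.

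In the Hochschild–Serre spectral sequence, $\alpha u^m$ is represented by $\alpha\otimes u^m|_K$. This element lies in the top row, which receives no differentials. ∎

### End of the proof of Theorem A

Let $n$ be even. Then $H^*(BSO(n))=R\oplus eR$, where $R$ is the Pontryagin ring and $e$ is the Euler class. Reversing the transverse orientation fixes $R$ and negates $e$. So $\ker\nu^*$ splits along this decomposition. By §4, it suffices to prove that the classes $\nu^*(e\,s_\mu)$ with $|\mu|=k$ are independent when $4k\le n$.

For $r\ge1$, consider $\mathcal H_{1,2}$ over $X_{2r}$. It has codimension $2r+2$ and Euler class $e(E)x$. Its total Pontryagin class is $1+x^2$, because $E$ is flat. By (1) and Lemma 6, there is a homology class $z_r$ with $\langle e(\nu)x^{2r},z_r\rangle=1$. For $r=0$, the foliation of $S^2$ by points has the same property.

Let $\lambda$ be a partition of $k$. Then $\sum_i(2\lambda_i+2)\le4k\le n$. Pad $\lambda$ with zeros until this sum equals $n$, and form the product cycle $\prod_i z_{\lambda_i}$. For degree reasons, a monomial $e\prod_i x_i^{2r_i}$ pairs non-trivially with it only when $r_i=\lambda_i$ for all $i$. Hence $e\,s_\mu$ evaluates to $\delta_{\lambda\mu}$. ∎

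### Proof of Theorem B

Let $n=m+2$ with $m\ge3$ odd, and put $r=(m+1)/2$. By Lemma 6, the classes $h_I(E)u^m$ with $I\subset\{3,5,\dots,m\}$ are independent. By Thom's theorem, they remain independent on some finite union $X$ of closed manifolds mapping to $X_m$.

The structure on $X$ consists of a flat $\Pi$-bundle and a section of the associated $\mathbb R^m$-bundle. We may take this section to be smooth. Then $(P,\mathcal H_{1,2})$ has smooth charts, and its secondary classes can be computed by Chern–Weil theory [B2].

Restrict the two kinds of charts to $|\zeta|<2$ and $|\zeta|>1/2$. On their target discs choose rotation invariant metrics which both pull back to $|d\zeta/\zeta|$ on the overlap. All transition germs are then affine in $v$ and, for fixed $v$, isometric in $w$.

On each chart, pull back the product of the flat connection and the Levi-Civita connection of the disc. Patch these by a partition of unity. The result is a Bott connection $\nabla$. It preserves $N$, is metric on $N$, and induces the flat connection on $\nu/N=\pi^*E$.

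Choose a splitting $\nu=N\oplus\pi^*E$. As metric connection on $\nu$, take the sum of $\nabla|_N$ and a metric connection pulled back from $E$. The segment joining it to $\nabla$ consists of block triangular connections with constant $N$-block. The total Chern form of that real metric block is $1+c_2(N)$, where $c_2(N)$ represents $p_1(N)=x^2$. Consequently, as forms,
$$c_2(\nu)=c_2(N),\qquad h_i(\nu)=h_i(E)+c_2(N)\,h_{i-2}(E)\quad(i\ge3\text{ odd}).$$

Since $2(r+1)>n$, Bott vanishing gives $c_2(N)^{r+1}=0$ as a form. Therefore $\Delta(h_Ic_2^r)=\pi^*h_I(E)\,x^{m+1}$. By (1),
$$\pi_!\Delta(h_Ic_2^r)=(1-2^{m+1})\,h_I(E)\,u^m .$$
These classes are linearly independent.

For $i\ge3$ we have $i+2r\ge n+2$. So $h_Ic_2^r$ is already a cocycle in $WO_{n+1}$, and is rigid. This proves the odd case.

If $\min I\ge5$, then $h_Ic_2^r$ is also a cocycle in $WO_{n+2}$, and so is rigid in codimension $n+1$. Adding a trivial transverse direction does not change its value on $P$. This proves the even case. ∎

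**Remark.** Each non-zero class in Theorems A and B is non-zero for an actual foliation of a closed manifold. Detect it on a closed manifold $Q$ with a Haefliger structure. The tangent bundle of $S(\nu\oplus\mathbb R)\times S^1$ contains the pull-back of $\nu$. By Thurston's existence theorem for $n\ge2$ [T2], the pulled-back structure is therefore homotopic to a foliation. The projection to $Q$ has a section, so it is injective on cohomology.
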